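\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\uE}{\underline{E}}

\begin{document}

\title[Slow exponential growth and $K$-homology]{Slow exponential growth representations and the $K$-homology of reduced $C^*$-algebras of hyperbolic groups}
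\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K35; Secondary 46L80, 20F67}
\keywords{$K$-homology, Hyperbolic groups, Gamma element, Slow exponential growth representations}

\begin{abstract}
We prove that the gamma element of a hyperbolic group $\Gamma$ acts as the identity on $KK(A\rtimes_r\Gamma,B)$ for every separable $\Gamma$-$C^*$-algebra $A$ and every separable nuclear $C^*$-algebra $B$. This is the $K$-homology counterpart of the Baum--Connes conjecture with coefficients. As a corollary, the $K$-homology of $C^*_r(\Gamma)$ is the $K$-theory of $B\Gamma$ for every torsion-free hyperbolic group, including those with property (T). The same holds for torsion-free lattices in $\Sp(n,1)$ and $\mathrm F_{4(-20)}$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Gamma$ be a countable group, and assume for a moment that $B\Gamma$ is a finite complex. A Fredholm module over $C^*_r(\Gamma)$ consists of two unitary representations, weakly contained in the regular one, and a Fredholm operator which intertwines them modulo compact operators. It determines a family of Fredholm operators over $B\Gamma$. The index of this family gives a map
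\[
\mu^*\colon K^*(C^*_r(\Gamma))\to K^*(B\Gamma),
\]
which is dual to the Baum--Connes assembly map. For arbitrary $\Gamma$, a $\Gamma$-$C^*$-algebra $A$ and a $C^*$-algebra $B$, it takes the form
\[
\mu^*_{A,B}\colon KK_*(A\rtimes_r\Gamma,B)\to RKK^\Gamma_*(\uE\Gamma;A,B).
\]
When $\Gamma$ has a gamma element $\gamma$, this map is onto. It is injective exactly when $\gamma$ acts as the identity on its source.

If $\Gamma$ is a-T-menable, then $\gamma=1$ by Higson and Kasparov \cite{HK}, and $\mu^*_{A,B}$ is always bijective. Property (T) changes the situation. For a hyperbolic group, $\gamma$ exists \cite{KS} and acts as the identity on the $K$-theory of all reduced crossed products \cite{Laf12}. But Skandalis \cite{Sk} showed that for lattices in $\Sp(n,1)$, $n\geq2$, the image of $\gamma$ in $KK(C^*_r(\Gamma),C^*_r(\Gamma))$ is not $1$, and that $C^*_r(\Gamma)$ is not $KK$-equivalent to any nuclear algebra. So the universal coefficient theorem cannot be used to pass from $K$-theory to $K$-homology.

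The closest earlier work on $K^*(C^*_r(\Gamma))$ is that of Emerson and Nica \cite{EN} on finite summability, and that of Nishikawa and Proietti \cite{NPr} on Spanier--Whitehead duality. These results reach the summand cut out by $\gamma$, and the whole group when $\gamma=1$. The problem is whether anything lies outside this summand. To our knowledge it has not been decided for any infinite group with property (T). It is the analogue for discrete groups of a hypothesis of Kasparov on almost connected groups, which is recalled in \cite[Introduction]{JN}.

We solve this problem for hyperbolic groups.

\begin{introtheorem}[See Corollary \ref{cor_hyp}]\label{A}
Let $\Gamma$ be a hyperbolic group. Then $\mu^*_{A,B}$ is an isomorphism for every separable $\Gamma$-$C^*$-algebra $A$ and every separable nuclear $C^*$-algebra $B$.
\end{introtheorem}

The example of Skandalis shows that the nuclearity of $B$ cannot be dropped.

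\begin{introcorollary}[See Corollaries \ref{cor_uct} and \ref{cor_perm}]\label{B}
If $\Gamma$ is hyperbolic, the universal coefficient theorem holds for $KK(C^*_r(\Gamma),B)$ whenever $B$ is separable and nuclear. If $\Gamma$ is a torsion-free hyperbolic group, or a torsion-free lattice in $\Sp(n,1)$ or $\mathrm F_{4(-20)}$, then
\[
K^*(C^*_r(\Gamma))\cong K^*(B\Gamma).
\]
\end{introcorollary}

Our starting point is the idea carried out by Julg and Nishikawa \cite{JN} for $\Sp(n,1)$. A homotopy which cannot reach the trivial representation through unitary representations may still reach it, at the cost of an arbitrarily small exponent:
\begin{equation}\label{eq_slow}
\|\pi(g)\|\leq C(s)\,e^{s\ell(g)}\qquad(s>0).
\end{equation}
Such homotopies go back to discussions between Higson, Julg and Lafforgue. For hyperbolic groups, Lafforgue \cite{Laf12} constructed one from $\gamma$ to $1$ for each $s>0$, and we use his theorem as an input. Nothing is known about the constant $C(s)$. In $K$-theory this does no harm. A class there is given by a single projection, and the argument of Higson and Lafforgue \cite{Laf10} makes $C(s)$ disappear in a spectral radius. A $K$-homology class is given by a representation of the whole $C^*$-algebra, and its tensor product with $\pi$ is not such a representation. The following theorem says that \eqref{eq_slow} is nevertheless enough.

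\begin{introtheorem}[See Theorem \ref{thm_main}]\label{C}
Suppose that $\Gamma$ has finite asymptotic dimension with linear control for a proper length function $\ell$. Suppose that $z\in KK^\Gamma(\C,\C)$ is, for every $s>0$, homotopic to zero through representations satisfying \eqref{eq_slow}. Then $z^2$ acts as zero on $KK_*(A\rtimes_r\Gamma,B)$ for all separable $A$ and all separable nuclear $B$.
\end{introtheorem}

The main step spends a small exponent once more, this time to remove the constant. Using cut-off functions which decay slightly faster than $\pi$ grows, we embed $\pi\otimes\lambda$ in a multiple of the regular representation $\lambda$. The embedding may distort norms badly. Its failure to be equivariant, measured in the norm of the target, is only of order $s$. Hence an invariant subspace is sent to an almost reducing one. The use of covers with linear control to localise $\pi\otimes\lambda$ is taken from \cite{Laf10}. It remains to make the homotopies for different $s$ compatible. This is a $\varprojlim^1$ problem of the kind studied in \cite{WY}, and we remove it by squaring, as in the classical proof that a composite of two phantom maps vanishes.

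We close with the limits of the method. By \cite{JN}, Julg's BGG element \cite{Julg} for $\Sp(n,1)$ is homotopic to $1$ through representations satisfying \eqref{eq_slow}. The symmetric space has finite asymptotic dimension with linear control \cite{LS}. So the equality of that element with $\gamma$, which is \cite[Conjecture 1]{Julg} and is not used here, extends Theorem \ref{A} to every discrete subgroup of $\Sp(n,1)$. For lattices of higher rank, strong property (T) rules out the homotopies we need \cite{Laf10}, and we obtain no result.

\section{Preliminaries}

Groups are countable and discrete. The algebras $A$ and $B$ are always separable. Hilbert modules are countably generated, and operators on them are adjointable. We write $\cL(E)$ and $\cK(E)$ for the operators and the compact operators on $E$, and $\cK=\cK(\ell^2)$. For $z\in KK^\Gamma(\C,\C)$, let
\[
z_A\in KK(A\rtimes_r\Gamma,A\rtimes_r\Gamma)
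\]
be the reduced descent of $1_A\otimes z$ \cite{Kas88}. The map $z\mapsto z_A$ is a unital ring homomorphism, and it is natural for equivariant $*$-homomorphisms.

A $\Gamma$-$C^*$-algebra is \emph{weakly contractible} if it is zero in $KK^H$ for every finite subgroup $H$. Let $\partial\in KK^\Gamma(P,\C)$ be the Dirac morphism of Meyer and Nest. We need the following facts from \cite[Sections 4 and 7--9]{MN}.
\begin{enumerate}
\item[(P1)] The cone of $\partial\otimes1_A$ is weakly contractible. If $A$ is weakly contractible, then $P\otimes A$ is zero in $KK^\Gamma$.
\item[(P2)] The algebra $P$ lies in the localising subcategory generated by the $C_0(\Gamma/H)$ with $H$ finite. So a localising subcategory of $KK$ which contains $A\rtimes H$ for all finite $H$ also contains $(P\otimes A)\rtimes_r\Gamma$.
\item[(P3)] If $\Gamma$ acts trivially on $B$, then $KK_*((P\otimes A)\rtimes_r\Gamma,B)\cong RKK_*^\Gamma(\uE\Gamma;A,B)$. We define $\mu^*_{A,B}$ as the map induced by $\partial$, followed by this isomorphism.
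\item[(P4)] If $\Gamma$ has a gamma element, then $\gamma=\beta\otimes_P\partial$ for some $\beta\in KK^\Gamma(\C,P)$ with $\partial\otimes\beta=1_P$. In particular $\gamma^2=\gamma$, the map $\mu^*_{A,B}$ is onto, and its kernel is the image of $(1-\gamma)_A$.
\end{enumerate}

Let $\ell$ be a proper length function on $\Gamma$, and put $d(x,y)=\ell(xy^{-1})$. Thus $d(gx,x)=\ell(g)$. We say that $(\Gamma,\ell)$ has \emph{finite asymptotic dimension with linear control} if there are $m,K\geq1$ with the following property. For every $R\geq1$, the group is covered by nonempty sets $\Omega_i$ such that
\begin{equation}\label{eq_cover}
\operatorname{diam}\Omega_i\leq KR,\qquad \#\{i\mid d(x,\Omega_i)\leq R\}\leq m\quad(x\in\Gamma).
\end{equation}
A hyperbolic group with a word length has this property, by the construction in \cite{Roe}. Indeed, cut $\Gamma$ into annuli of integer width $N$, where $3R\leq N\leq4R$. Choose a geodesic from $e$ to each point. Sort the points of the annulus $kN\leq\ell<(k+1)N$ according to the vertex of length $\max(k-1,0)N$ on that geodesic. The classes have diameter at most $4N$. A ball of radius $R$ meets at most two annuli, and by thinness of triangles it meets a bounded number of classes in each.

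Let $Y$ be a second countable locally compact space and $\cE$ a Hilbert $C_0(Y,B)$-module. A \emph{locally bounded operator} on $\cE$ is a compatible family of operators on the restrictions of $\cE$ to the compact subsets of $Y$. It is \emph{locally compact} if all these operators are compact. If their norms are bounded, the family defines an element of $\cL(\cE)$.

\begin{definition}
A \emph{cycle over $Y$} is a triple $(\cH,\pi,F)$. Here $\cH$ is a graded Hilbert $C_0(Y)$-module, $\pi$ is a representation of $\Gamma$ by even invertible locally bounded operators, and $F$ is an odd locally bounded operator such that $F^2-1$ and all $[F,\pi(g)]$ are locally compact. The cycle has \emph{rate $s$} over a compact set $Z\subset Y$ if, for some $C$, we have $\|\pi(g)\|\leq Ce^{s\ell(g)}$ over $Z$ for all $g$.

A class $z\in KK^\Gamma(\C,\C)$ is \emph{slowly trivial} if it has a representative $\mathbf z$, with unitary representation and self-adjoint operator, such that for every $s>0$ some cycle of rate $s$ over $[0,1]$ has fibre $\mathbf z$ at $0$ and the zero module at $1$.
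\end{definition}

\begin{theorem}[Lafforgue {\cite[Th\'eor\`eme 1.3]{Laf12}}]\label{thm_laf}
If $\Gamma$ is hyperbolic and $\ell$ is a word length, then $1-\gamma$ is slowly trivial.
\end{theorem}

Suppose that $A$ is unital, and let $u_g\in A\rtimes_r\Gamma$ be the canonical unitaries. A unital representation $\varphi_0$ of $A$ on a Hilbert module $E_0$ induces a \emph{regular representation} $\varphi$ of $A\rtimes_r\Gamma$ on $\ell^2(\Gamma,E_0)$:
\[
(\varphi(a)f)(x)=\varphi_0(x^{-1}\cdot a)f(x),\qquad (\varphi(u_g)f)(x)=(\lambda(g)f)(x)=f(g^{-1}x).
\]
The following theorem is the only place where nuclearity enters.

\begin{theorem}[Kasparov \cite{Kas80}]\label{thm_abs}
Let $D$ be a separable unital $C^*$-algebra and let $B$ be nuclear. Let $\rho$ be a faithful unital representation of $D$ on a separable Hilbert space $H$, whose image contains no nonzero compact operator. For every unital representation $\rho'$ of $D$ on $\ell^2\otimes B$, the sum $\rho'\oplus(\rho\otimes1)$ is unitarily equivalent, modulo compact operators, to the representation $\rho\otimes1$ on $H\otimes B$.
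\end{theorem}

Finally, let $D$ be separable. A \emph{semisplit extension} is a completely positive contraction $\chi\colon D\to M(B\otimes\cK)$ which is multiplicative modulo $B\otimes\cK$. It has a class in $KK_1(D,B)$. An odd Kasparov cycle $(E,\varphi,F)$ corresponds to the compression of $\varphi$ by $(1+F)/2$; see \cite[Section 17.6]{Bl}. If $(e_t)$ is a continuous approximate unit of $B\otimes\cK$ which is quasi-central for $\chi(D)$, the Connes--Higson construction \cite{CH} gives the asymptotic morphism
\begin{equation}\label{eq_CH}
C_0(0,1)\otimes D\to B\otimes\cK,\qquad h\otimes b\mapsto h(e_t)\chi(b).
\end{equation}

\begin{theorem}[Houghton-Larsen and Thomsen \cite{HLT}]\label{thm_HLT}
The Connes--Higson construction is a bijection from $KK_1(D,B)$ to the set of homotopy classes of completely positive asymptotic morphisms from $C_0(0,1)\otimes D$ to $B\otimes\cK$. Here the homotopies are also completely positive.
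\end{theorem}

\section{Main result}

\begin{theorem}\label{thm_main}
Let $(\Gamma,\ell)$ have finite asymptotic dimension with linear control, and let $z\in KK^\Gamma(\C,\C)$ be slowly trivial. For every $\Gamma$-$C^*$-algebra $A$, every nuclear $B$ and every $\xi\in KK_*(A\rtimes_r\Gamma,B)$,
\[
z_A\otimes z_A\otimes\xi=0.
\]
\end{theorem}

The proof occupies Sections \ref{sec_red}--\ref{sec_tech}. We first draw the consequences.

\begin{corollary}\label{cor_hyp}
If $\Gamma$ is hyperbolic, then $\mu^*_{A,B}$ is an isomorphism for all $A$ and all nuclear $B$.
\end{corollary}

\begin{proof}
The class $z=1-\gamma$ is idempotent, and it is slowly trivial by Theorem \ref{thm_laf}. So $z_A$ acts as zero, and (P4) applies.
\end{proof}

\begin{corollary}\label{cor_uct}
Let $\Gamma$ be hyperbolic.
\begin{enumerate}
\item If $\Gamma$ is torsion-free, then $K^*(C^*_r(\Gamma))\cong K^*(B\Gamma)$.
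\item For nuclear $B$ there is an exact sequence
\[
0\to\operatorname{Ext}(K_*(C^*_r(\Gamma)),K_{*+1}(B))\to KK(C^*_r(\Gamma),B)\to\operatorname{Hom}(K_*(C^*_r(\Gamma)),K_*(B))\to0.
\]
\item If $A\rtimes_r\Gamma$ is nuclear, it is $KK$-equivalent to $(P\otimes A)\rtimes_r\Gamma$. If in addition $A\rtimes H$ lies in the bootstrap class for every finite subgroup $H$, then so does $A\rtimes_r\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), $B\Gamma$ can be taken finite, and $RKK^\Gamma_*(E\Gamma;\C,\C)=K^*(B\Gamma)$.

For (2), the algebra $P\rtimes_r\Gamma$ lies in the bootstrap class by (P2), so the sequence is exact for it \cite{RS}. The morphism from $P\rtimes_r\Gamma$ to $C^*_r(\Gamma)$ induces an isomorphism on $K$-theory by \cite{Laf12}, and on $KK_*(\,\cdot\,,B)$ by Corollary \ref{cor_hyp}. The sequence is natural, so (2) follows.

For (3), take $B=A\rtimes_r\Gamma$ and $\xi=1$. We get $\gamma_A=1$, and we conclude by (P4) and (P2).
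\end{proof}

The next corollary adapts two known arguments for the usual assembly map: the permanence results of \cite{CE,MN}, and the reduction by Dehn filling in \cite{NPe}.

\begin{corollary}\label{cor_perm}
Let $\mathcal D$ be the class of groups for which $\mu^*_{A,B}$ is an isomorphism for all $A$ and all nuclear $B$. It is closed under subgroups and finite products. It contains every finitely generated group which is hyperbolic relative to finitely many residually finite a-T-menable subgroups. In particular it contains all lattices in $\Sp(n,1)$ and $\mathrm F_{4(-20)}$.
\end{corollary}

\begin{proof}
Let $\cN$ be the localising subcategory of algebras $D$ with $KK_*(D,B)=0$ for all nuclear $B$. By (P1), $\Gamma\in\mathcal D$ if and only if $A\rtimes_r\Gamma\in\cN$ for every weakly contractible $A$. Induction from a subgroup preserves weak contractibility, and it preserves the reduced crossed product up to Morita equivalence. This handles subgroups.

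Let $q\colon\Gamma\to Q$ be onto. Suppose that $Q\in\mathcal D$ and that $q^{-1}(H)\in\mathcal D$ for every finite $H\leq Q$. We claim that $\Gamma\in\mathcal D$. Let $A$ be weakly contractible, and let $Q$ act on $A'=C_0(Q,A)\rtimes_r\Gamma$ by right translations. For every subgroup $H\leq Q$, the algebra $A'\rtimes_rH$ is Morita equivalent to $C_0(Q/H,A)\rtimes_r\Gamma$, and hence to $A\rtimes_rq^{-1}(H)$. It therefore lies in $\cN$ when $H$ is finite. By (P2) for $Q$ and the assumption $Q\in\mathcal D$, we get $A'\rtimes_rQ\in\cN$. So $A\rtimes_r\Gamma\in\cN$, as claimed.

If $\Gamma_1,\Gamma_2\in\mathcal D$, the claim applies first to $\Gamma_1\times H\to\Gamma_1$ for finite $H$, and then to $\Gamma_1\times\Gamma_2\to\Gamma_2$. This handles products.

Let $\Gamma$ be relatively hyperbolic as in the statement. By residual finiteness, each peripheral subgroup has a normal subgroup $N_i$ of finite index which avoids any given finite set of nontrivial elements. For a suitable finite set, the quotient $Q$ of $\Gamma$ by the normal closure of the $N_i$ is hyperbolic \cite{Osin}, and the kernel is a free product of conjugates of the $N_i$ \cite[Chapter 7]{DGO}. Countable free products and finite extensions of a-T-menable groups are a-T-menable \cite[Chapter 6]{CCJJV}. So the preimages of the finite subgroups of $Q$ lie in $\mathcal D$ by \cite{HK}, and the claim gives $\Gamma\in\mathcal D$. Finally, a lattice in $\Sp(n,1)$ or $\mathrm F_{4(-20)}$ is hyperbolic relative to its cusp subgroups \cite{Farb}, which are finitely generated and virtually nilpotent.
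\end{proof}

\section{Some reductions}\label{sec_red}

We start the proof of Theorem \ref{thm_main}. Replacing $B$ by its suspension if necessary, we may assume that $\xi$ has degree one. We may also assume that $A$ is unital. Indeed, the sequence
\[
0\to A\rtimes_r\Gamma\to A^+\rtimes_r\Gamma\to C^*_r(\Gamma)\to0
\]
is split exact, so $\xi$ extends to $A^+\rtimes_r\Gamma$, and $z_A$ is natural in $A$.

Put $D=A\rtimes_r\Gamma$. Take a faithful unital representation of $A$, of infinite multiplicity, on a separable Hilbert space $H_0$. The induced representation of $D$ satisfies the hypothesis of Theorem \ref{thm_abs}. After adding degenerate cycles, we can therefore represent $\xi$ by $(E,\varphi,F_0)$, where
\[
E=\ell^2(\Gamma,E_0),\qquad E_0=H_0\otimes B,
\]
and $\varphi$ is regular. The operator $F_0$ is self-adjoint, and $F_0^2-1$ and all $[F_0,\varphi(b)]$, $b\in D$, are compact.

From now on $Y=[0,1]\times[0,\infty)$, with coordinates $(r,t)$. We call $\{r=0\}$ the \emph{initial edge} and $\{r=1\}$ the \emph{final edge}. For $n\geq0$, put
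\[
Z_n=\{(r,t)\in Y\mid |t-n|\leq1\}.
\]
We first arrange the homotopies for different rates in two families.

\begin{lemma}\label{lem_two}
There are cycles $(\cH^j,\pi^j,F^j)$ over $Y$, for $j=0,1$, such that:
\begin{enumerate}
\item on the initial edge both are the constant cycle $\mathbf z$;
\item at each point of the final edge, one of $\cH^0$ and $\cH^1$ has zero fibre;
\item both have rate $2^{1-n}$ over $Z_n$, for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf h_n$ be a cycle of rate $2^{-n}$ over $[0,1]$ which joins $\mathbf z$ to zero. Pull it back to $Z_n$ by the map
\[
(r,t)\mapsto r\min\bigl(1,\,2-2|t-n|\bigr).
\]
The result is the constant cycle $\mathbf z$ where $r=0$ and where $|t-n|=1$. So the pull-backs with $n\equiv j \pmod 2$ glue to a cycle over $Y$, and (1) holds. The pull-back of $\mathbf h_n$ is zero where $r=1$ and $|t-n|\leq1/2$, which gives (2). Only $\mathbf h_{n-1}$, $\mathbf h_n$ and $\mathbf h_{n+1}$ occur over $Z_n$, which gives (3).
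\end{proof}

The usual formula for the Kasparov product does not need the representations to be unitary. We check this in the form we need. Let $\varepsilon$ denote the grading operator.

\begin{lemma}\label{lem_prod}
Let $(\cH,\pi,F)$ be a cycle over $Y$ and $\cE$ a Hilbert $C_0(Y,B)$-module. Let $G$ be a locally bounded operator on $\cE$ and $\cS$ a countable set of such operators. Suppose that $G^2-1$ and $[G,S]$, $S\in\cS$, are locally compact. Then there is an operator $0\leq M\leq1$ on $\cH\otimes_{C_0(Y)}\cE$ such that, for
\[
G'=M^{1/2}(F\otimes1)+(1-M)^{1/2}(\varepsilon\otimes G),
\]
the operators $G'^2-1$ and $[G',\pi(g)\otimes S]$ are locally compact for all $g\in\Gamma$ and $S\in\cS$.
\end{lemma}

\begin{proof}
Let $\cA_1\subset\cL(\cH)$ be the separable $C^*$-algebra generated by $\cK(\cH)$ and by the products of $1$, $\varepsilon$, $F$ and the $\pi(g)$ with functions in $C_c(Y)$. Define $\cA_2\subset\cL(\cE)$ in the same way from $\cK(\cE)$, $1$, $G$ and $\cS$. On the tensor product, consider the closed linear spans
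\[
J_1=\cK(\cH)\otimes\cA_2,\qquad J_2=\cA_1\otimes\cK(\cE),\qquad\Delta=\cA_1\otimes\cA_2.
\]
The product $J_1J_2$ consists of compact operators, and $[\Delta,J_1]\subset J_1$. Kasparov's technical theorem \cite[Section 14.6]{Bl} gives $0\leq M\leq1$ such that $MJ_1$, $(1-M)J_2$ and $[M,\Delta]$ consist of compact operators.

We compute modulo locally compact operators. Since $F\varepsilon+\varepsilon F=0$,
\[
G'^2-1\equiv M\bigl((F^2-1)\otimes1\bigr)+(1-M)\bigl(1\otimes(G^2-1)\bigr)\equiv0.
\]
Since $\pi(g)$ commutes with $\varepsilon$,
\[
[G',\pi(g)\otimes S]\equiv M^{1/2}\bigl([F,\pi(g)]\otimes S\bigr)+(1-M)^{1/2}\bigl(\varepsilon\pi(g)\otimes[G,S]\bigr)\equiv0.\qedhere
\]
\end{proof}

Apply this lemma to the cycle $j=0$ of Lemma \ref{lem_two} and to the constant field $(E,F_0)$. Here $\cS$ consists of the $\lambda(g)$ and of the $\varphi(a)$ for $a$ in a countable dense subset of $A$. Then apply it to the cycle $j=1$ and to the result, keeping the operators $\pi^0(g)\otimes\lambda(g)$ and $1\otimes\varphi(a)$. With
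\[
\cH=\cH^1\otimes_{C_0(Y)}\cH^0,\qquad\pi=\pi^1\otimes\pi^0,
\]
we obtain a locally bounded operator $F$ on
\[
\cE=\cH\otimes E=\ell^2(\Gamma,\cH\otimes E_0).
\]
We write $U_g=\pi(g)\otimes\lambda(g)$, and we abbreviate $1\otimes\varphi(a)$ to $\varphi(a)$. These objects have the following properties.
\begin{enumerate}
\item[(a)] The operators $F^2-1$, $[F,U_g]$ and $[F,\varphi(a)]$ are locally compact for all $g\in\Gamma$ and $a\in A$.
\item[(b)] Over $Z_n$ we have $\|\pi(g)\|\leq C_ne^{s_n\ell(g)}$, where $s_n=2^{2-n}$ and $C_n\geq1$.
\item[(c)] The module $\cE$ is zero on the final edge.
\item[(d)] On the initial edge $\pi$ is unitary, and $F-F^*$ is locally compact. There the $U_g$ and $\varphi(a)$ integrate to a $*$-representation $\varphi_\pi$ of $D$. The fibre of $(\cE,\varphi_\pi,F)$ at $(0,0)$ represents $z_A\otimes z_A\otimes\xi$.
\end{enumerate}
In (d), the representation $\varphi_\pi$ is defined on the reduced crossed product by Fell's absorption principle. For unitary data, the operator of Lemma \ref{lem_prod} is the standard Kasparov product with the descent of $\mathbf z$; see \cite[Section 18.4]{Bl}.

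Away from the initial edge we have no representation of $D$, so this is not yet a homotopy in $KK$-theory. We shall turn it into a homotopy of the following weaker kind. An \emph{asymptotic extension} of $D$ by $B$ is a family of completely positive contractions
\[
\chi_t\colon D\to M(B\otimes\cK)\qquad(t\geq0),
\]
pointwise strictly continuous in $t$, with the following property. For all $b,b'\in D$, the uniform distance on $[n,n+1]$ from the function
\[
t\mapsto\chi_t(bb')-\chi_t(b)\chi_t(b')
\]
to $C([n,n+1],B\otimes\cK)$ tends to zero as $n\to\infty$. A \emph{homotopy} is an asymptotic extension by $C([0,1],B)$. We regard a semisplit extension as a constant family.

\begin{lemma}\label{lem_asym}
If two semisplit extensions are joined by a finite chain of homotopies of asymptotic extensions, then they have the same class in $KK_1(D,B)$.
\end{lemma}

\begin{proof}
Let $(\chi_t)$ be an asymptotic extension. There is a norm continuous family of positive contractions $e_t\in B\otimes\cK$ such that, for all $b,b'\in D$,
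\begin{equation}\label{eq_qc}
\|[e_t,\chi_t(b)]\|\to0,\qquad\|(1-e_t)(\chi_t(bb')-\chi_t(b)\chi_t(b'))\|\to0.
\end{equation}
To see this, exhaust a dense subset of $D$ by finite sets. For the $n$-th set, take a suitable element of a quasi-central approximate unit of $C([n-1,n+1],B\otimes\cK)$. Then patch these elements with a partition of unity in $t$.

By \eqref{eq_qc}, the formula $h\otimes b\mapsto h(e_t)\chi_t(b)$ defines an asymptotic morphism from $C_0(0,1)\otimes D$ to $B\otimes\cK$. It is asymptotically equal to a completely positive one. Indeed, let $\beta_{j,k}$ be the Bernstein polynomials of degree $k$, and consider the completely positive contractions
\[
f\mapsto\sum_{j=1}^{k-1}\beta_{j,k}(e_t)^{1/2}\,\chi_t(f(j/k))\,\beta_{j,k}(e_t)^{1/2}\qquad(f\in C_0((0,1),D)).
\]
It suffices to let $k$ tend to infinity slowly enough with $t$, interpolating linearly between consecutive values of $k$.

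The conditions \eqref{eq_qc} are convex in $(e_t)$. Also, two asymptotically equal completely positive asymptotic morphisms are joined by a linear homotopy. So the completely positive homotopy class that we obtain does not depend on the choices. Applying the construction over $C([0,1],B)$ shows that this class is a homotopy invariant of $(\chi_t)$. For a constant semisplit extension it is the class of \eqref{eq_CH}. The lemma now follows from Theorem \ref{thm_HLT}.
\end{proof}

For a locally bounded operator $X$, let $\|X\|_n$ be its norm over $[0,1]\times[n,n+1]$. Let $\|X\|_n^{\mathrm{ess}}$ be its norm over the same set modulo compact operators. Theorem \ref{thm_main} reduces to the following statement.

\begin{lemma}\label{lem_key}
There are a completely positive contraction $\psi\colon D\to\cL(\cE)$ and a positive contraction $p\in\cL(\cE)$ such that, for all $b,b'\in D$:
\begin{enumerate}
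\item $\|\psi(bb')-\psi(b)\psi(b')\|_n\to0$;
\item $p^2-p$ is locally compact, and $\|[p,\psi(b)]\|^{\mathrm{ess}}_n\to0$;
\item on the initial edge, $p-(1+F)/2$ is locally compact, and $\psi(b)-\varphi_\pi(b)$ tends to zero in norm as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_main}, assuming Lemma \ref{lem_key}]
By Kasparov's stabilisation theorem \cite{Kas80}, we can regard $\cE$ as a direct summand of $\ell^2\otimes C_0(Y,B)$. By (1) and (2), the map $\chi(b)=p\psi(b)p$ is then a homotopy of asymptotic extensions, with homotopy parameter $r$. It is zero at $r=1$ by (c).

On the initial edge, put $\chi'(b)=p\varphi_\pi(b)p$. By (a), (d) and (3), the map $\chi'$ is multiplicative modulo locally compact operators. By (3), it is joined to $\chi|_{r=0}$ by a linear homotopy. The family $\chi'_{\theta t}$, $\theta\in[0,1]$, is a homotopy from $\chi'$ to the constant family $\chi'_0$. The class of $\chi'_0$ is $z_A\otimes z_A\otimes\xi$ by (d). This class is zero by Lemma \ref{lem_asym}.
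\end{proof}

\section{Proof of Lemma \ref{lem_key}}

We need the following estimate. Its point is that the error is compared with $V^*V$, and that the bound $\kappa(g)$ does not involve $C$. The constant $K$ is the one in \eqref{eq_cover}.

\begin{lemma}\label{lem_tech}
Let $s>0$, let $C\geq1$, and let $S\subset\Gamma$ be finite. There are a countable set $I$, points $x_i\in\Gamma$ and functions $w_i\colon\Gamma\to[0,1]$, for $i\in I$, with $\sum_iw_i^2=1$ and with the following property.

Let $\pi$ be a representation of $\Gamma$ by invertible operators on a Hilbert module $\mathcal M$, such that $\|\pi(g)\|\leq Ce^{s\ell(g)}$ for all $g$. Put $U_g=\pi(g)\otimes\lambda(g)$ on $\ell^2(\Gamma,\mathcal M)$. Then the formula
\[
(Vf)(x)=\sum_{i\in I}w_i(x)\,\delta_i\otimes\pi(x_ix^{-1})f(x)
\]
defines an operator $V\colon\ell^2(\Gamma,\mathcal M)\to\ell^2(\Gamma,\ell^2(I)\otimes\mathcal M)$ such that $V^*V$ is invertible. For $g\in S$, the operator $\Theta_g=\lambda(g)V-VU_g$ satisfies
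\[
\Theta_g^*\Theta_g\leq\kappa(g)^2\,V^*V,\qquad\kappa(g)=2\bigl(e^{10(K+1)s\ell(g)}-1\bigr)+s.
\]
\end{lemma}

We prove this in Section \ref{sec_tech} and now deduce Lemma \ref{lem_key}.

For each $n$, apply Lemma \ref{lem_tech} to the restriction of $\cH\otimes E_0$ to $Z_n$. We use the constants $s_n$ and $C_n$ of (b) and the set $S_n=\{g\mid\ell(g)\leq n\}$. This gives an index set $I_n$, an operator $V_n$ over $Z_n$ and a function $\kappa_n$. Since $s_n\to0$, we have $\kappa_n(g)\to0$ for each $g$.

Choose continuous functions $c_n\geq0$ on $[0,\infty)$, supported in $|t-n|<1$, with $\sum_nc_n^2=1$. Let $I$ be the disjoint union of the $I_n$, and put
\[
V=\bigoplus_nc_n(t)V_n\colon\ \cE\to\cE'=\ell^2(\Gamma,\ell^2(I)\otimes\cH\otimes E_0).
\]
This operator is locally bounded, and $V^*V=\sum_nc_n^2V_n^*V_n$ has a locally bounded inverse. The module $\cE'$ carries a regular representation $\varphi'$ of $D$, induced from the action of $A$ on $E_0$. The operator $V$ preserves the variable $x\in\Gamma$ and does not act on $E_0$. Hence
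\[
V\varphi(a)=\varphi'(a)V\qquad(a\in A).
\]

Define
\[
T=(V^*V)^{1/2},\qquad W=VT^{-1},\qquad\widetilde U_g=TU_gT^{-1},\qquad\psi(b)=W^*\varphi'(b)W.
\]
Then $W$ is an isometry, so $\psi\colon D\to\cL(\cE)$ is a completely positive contraction. The operator $T$ commutes with $\varphi(A)$. So $W\varphi(a)=\varphi'(a)W$ and $\psi(a)=\varphi(a)$ for $a\in A$.

Put $\Theta_g=\lambda(g)V-VU_g$. Over $[0,1]\times[n,n+1]$, only $V_n$ and $V_{n+1}$ contribute to $V$. So for $n\geq\ell(g)$ we have
\[
\Theta_g^*\Theta_g\leq\max(\kappa_n(g),\kappa_{n+1}(g))^2\,T^2
\]
over this set. Since $\Theta_gT^{-1}=\lambda(g)W-W\widetilde U_g$, it follows that
\begin{equation}\label{eq_int}
\|\lambda(g)W-W\widetilde U_g\|_n\to0,\qquad\|\psi(u_g)-\widetilde U_g\|_n\to0.
\end{equation}

We prove (1). Let $q=WW^*$. By \eqref{eq_int}, $\|(1-q)\lambda(g)q\|_n\to0$. Using this for $g$ and $g^{-1}$, we get $\|[q,\lambda(g)]\|_n\to0$. Also, $q$ commutes with $\varphi'(A)$. As $A$ and the $u_g$ generate $D$, we have $\|[q,\varphi'(b)]\|_n\to0$ for all $b\in D$. Now (1) follows from
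\[
\psi(bb')-\psi(b)\psi(b')=W^*\varphi'(b)(1-q)\varphi'(b')W.
\]

Next we define $p$. Put
\[
e=\tfrac12\,T(1+F)T^{-1},\qquad p_0=ee^*\bigl(1+(e-e^*)(e^*-e)\bigr)^{-1}.
\]
By (a), modulo locally compact operators, $e$ is an idempotent which commutes with the $\widetilde U_g$ and with $\varphi(A)$. Its norm may be very large, but we shall only use its range. By Kaplansky's formula \cite[Proposition 4.6.2]{Bl}, modulo locally compact operators, $p_0$ is the self-adjoint projection with $p_0e\equiv e$ and $ep_0\equiv p_0$. Let $p$ be obtained from $(p_0+p_0^*)/2$ by applying the function $\tau\mapsto\max(0,\min(\tau,1))$. Then $p$ is a positive contraction in $\cL(\cE)$, and $p-p_0$ is locally compact. In particular $p^2-p$ is locally compact.

Let $X$ be one of the $\widetilde U_g$ or $\varphi(a)$. Modulo locally compact operators,
\[
(1-p)Xp\equiv(1-p)Xep\equiv(1-p)eXp\equiv0.
\]
Together with \eqref{eq_int}, this gives
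\[
\|(1-p)\psi(b)p\|_n^{\mathrm{ess}}\to0\qquad\text{for }b\in A\cup\{u_g\mid g\in\Gamma\}.
\]
This set of elements $b$ is closed under adjoints, and $\psi(b^*)=\psi(b)^*$. So $\|[p,\psi(b)]\|^{\mathrm{ess}}_n\to0$ for all of them. By (1), the elements of $D$ with this property form a closed subalgebra. This proves (2).

On the initial edge $\pi$ is unitary, so $V^*V=1$, because $\sum_iw_i^2=1$ and $\sum_nc_n^2=1$. Thus $T=1$ there. Consequently $e=(1+F)/2$, which is a self-adjoint projection modulo locally compact operators, and $p\equiv e$. Moreover $\widetilde U_g=\varphi_\pi(u_g)$ there. By \eqref{eq_int}, $\psi(b)-\varphi_\pi(b)$ tends to zero for $b=u_g$, and it is zero for $b\in A$. By (1), it tends to zero for all $b\in D$. This proves (3), and only Lemma \ref{lem_tech} remains.

\section{The technical estimate}\label{sec_tech}

Let $s$, $C$ and $S$ be as in Lemma \ref{lem_tech}, and put $\eta=5(K+1)s$. Let $R\geq1$ satisfy $R\geq2\ell(g)$ for all $g\in S$. We shall take $R$ large at the end. Choose a cover $(\Omega_i)_{i\in I}$ as in \eqref{eq_cover}, and points $x_i\in\Omega_i$. Define
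\[
\delta=e^{-\eta R/2},\qquad v_i(x)=\max\bigl(e^{-\eta d(x,\Omega_i)}-\delta,\,0\bigr),\qquad w_i(x)=\frac{v_i(x)}{\bigl(\sum_jv_j(x)^2\bigr)^{1/2}}.
\]
The denominator is nonzero, since $v_i(x)=1-\delta$ when $x\in\Omega_i$. The set
\[
I(x)=\{i\mid d(x,\Omega_i)\leq R\}
\]
has at most $m$ elements.

We first show that the $w_i$ vary slowly in the multiplicative sense, up to an error of order $\delta$.

\begin{lemma}\label{lem_weights}
Let $g\in S$, $x\in\Gamma$ and $\theta=e^{\eta\ell(g)}$. If $i\notin I(x)$, then $w_i(x)=w_i(gx)=0$. If $i\in I(x)$, then
\[
|w_i(gx)-w_i(x)|\leq(\theta^2-1)\,w_i(x)+2\sqrt m\,(\theta^2+1)\,\delta.
\]
\end{lemma}

\begin{proof}
If $i\notin I(x)$, both $x$ and $gx$ are at distance more than $R/2$ from $\Omega_i$. This gives the first assertion.

For the second, work in the Euclidean space $\mathbb R^{I(x)}$. Consider the vectors $a$ and $a'$ with coordinates
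\[
a_i=e^{-\eta d(x,\Omega_i)},\qquad a'_i=e^{-\eta d(gx,\Omega_i)}.
\]
Each has a coordinate equal to $1$, because any member of the cover which contains $x$ or $gx$ has its index in $I(x)$. Since $\theta^{-1}a_i\leq a_i'\leq\theta a_i$, the unit vectors $\hat a=a/|a|$ and $\hat a'=a'/|a'|$ satisfy
\[
|\hat a'_i-\hat a_i|\leq(\theta^2-1)\,\hat a_i.
\]
The vectors $v(x)$ and $v(gx)$ are within $\sqrt m\,\delta$ of $a$ and $a'$ respectively. For nonzero vectors we have $\bigl|v/|v|-a/|a|\bigr|\leq2|v-a|/|a|$. Hence
\[
|w(x)-\hat a|\leq2\sqrt m\,\delta,\qquad|w(gx)-\hat a'|\leq2\sqrt m\,\delta.
\]
Therefore
\[
|w_i(gx)-w_i(x)|\leq(\theta^2-1)\bigl(w_i(x)+2\sqrt m\,\delta\bigr)+4\sqrt m\,\delta,
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_tech}]
For $i\in I(x)$ we have $\ell(x_ix^{-1})\leq(K+1)R$. So $\pi(x_ix^{-1})$ and its inverse have norm at most
\[
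L=Ce^{s(K+1)R}.
\]
Since $\sum_iw_i^2=1$, the operator $V$ is bounded and adjointable, and
\begin{equation}\label{eq_VV}
L^{-2}\leq V^*V\leq L^2.
\end{equation}
Let $g\in S$. We have $(U_gf)(gx)=\pi(g)f(x)$ and $\pi(x_i(gx)^{-1})\pi(g)=\pi(x_ix^{-1})$. Hence
\[
(\Theta_gf)(gx)=\sum_{i\in I(x)}\bigl(w_i(x)-w_i(gx)\bigr)\,\delta_i\otimes\pi(x_ix^{-1})f(x).
\]
Square the bound of Lemma \ref{lem_weights}, and sum over $i$ and $x$. As an inequality between positive elements of the coefficient algebra, we get
\[
\langle\Theta_gf,\Theta_gf\rangle\leq2(\theta^2-1)^2\langle Vf,Vf\rangle+8m^2(\theta^2+1)^2\delta^2L^2\langle f,f\rangle.
\]
By \eqref{eq_VV},
\[
\Theta_g^*\Theta_g\leq\Bigl(2(\theta^2-1)^2+8m^2(\theta^2+1)^2(\delta L^2)^2\Bigr)V^*V.
\]
Our choice of $\eta$ gives
\[
\delta L^2=C^2e^{-(K+1)sR/2},
\]
and $m$, $K$ and $\theta$ do not depend on $R$. So for $R$ large, the second term in the bracket is at most $s^2$ for every $g\in S$. The bracket is then at most $(2(\theta^2-1)+s)^2=\kappa(g)^2$. This proves Lemma \ref{lem_tech} and completes the proof of Theorem \ref{thm_main}.
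\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{CE} J. Chabert and S. Echterhoff, Permanence properties of the Baum--Connes conjecture, \emph{Doc. Math.} 6 (2001), 127--183.

\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem{CH} A. Connes and N. Higson, D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante, \emph{C. R. Acad. Sci. Paris S\'er. I} 311 (1990), 101--106.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).

\bibitem{EN} H. Emerson and B. Nica, $K$-homological finiteness and hyperbolic groups, \emph{J. Reine Angew. Math.} 745 (2018), 189--229.

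\bibitem{Farb} B. Farb, Relatively hyperbolic groups, \emph{Geom. Funct. Anal.} 8 (1998), 810--840.

\bibitem{HK} N. Higson and G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001), 23--74.

\bibitem{HLT} T. G. Houghton-Larsen and K. Thomsen, Universal (co)homology theories, \emph{$K$-Theory} 16 (1999), 1--27.

\bibitem{Julg} P. Julg, How to prove the Baum--Connes conjecture for the groups $\Sp(n,1)$?, \emph{J. Geom. Phys.} 141 (2019), 105--119.

\bibitem{JN} P. Julg and S. Nishikawa, Slow exponential growth representations of $\Sp(n,1)$ at the edge of Cowling's strip, arXiv:2106.10536.

\bibitem{Kas80} G. Kasparov, Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu, \emph{J. Operator Theory} 4 (1980), 133--150.

\bibitem{Kas88} G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988), 147--201.

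\bibitem{KS} G. Kasparov and G. Skandalis, Groups acting properly on ``bolic'' spaces and the Novikov conjecture, \emph{Ann. of Math.} 158 (2003), 165--206.

\bibitem{Laf10} V. Lafforgue, Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes, in \emph{Quanta of maths}, Clay Math. Proc. 11, 2010, 323--345.

\bibitem{Laf12} V. Lafforgue, La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques, \emph{J. Noncommut. Geom.} 6 (2012), 1--197.

\bibitem{LS} U. Lang and T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, \emph{Int. Math. Res. Not.} (2005), 3625--3655.

\bibitem{MN} R. Meyer and R. Nest, The Baum--Connes conjecture via localisation of categories, \emph{Topology} 45 (2006), 209--259.

\bibitem{NPe} S. Nishikawa and N. Petrosyan, Dehn fillings, equivariant homology, and the Baum--Connes conjecture, preprint, 2025.

\bibitem{NPr} S. Nishikawa and V. Proietti, Groups with Spanier--Whitehead duality, \emph{Ann. $K$-Theory} 5 (2020), 465--500.

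\bibitem{Osin} D. Osin, Peripheral fillings of relatively hyperbolic groups, \emph{Invent. Math.} 167 (2007), 295--326.

\bibitem{Roe} J. Roe, Hyperbolic groups have finite asymptotic dimension, \emph{Proc. Amer. Math. Soc.} 133 (2005), 2489--2490.

\bibitem{RS} J. Rosenberg and C. Schochet, The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor, \emph{Duke Math. J.} 55 (1987), 431--474.

\bibitem{Sk} G. Skandalis, Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz), \emph{$K$-Theory} 1 (1988), 549--573.

\bibitem{WY} R. Willett and G. Yu, Controlled $KK$-theory and a Milnor exact sequence, arXiv:2011.10906.

\end{thebibliography}

\end{document}
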